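\documentclass[aps,pra,notitlepage,nofootinbib,onecolumn]{revtex4-1}
\usepackage{amssymb,amsmath,amsthm,braket,dsfont}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\id}{\mathds{1}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Acc}{\mathsf{A}}
\newcommand{\Prs}{\operatorname{Pr}^{*}}
\DeclareMathOperator{\tr}{tr}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Indefinite causal order as an exponential resource over interactive quantum communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Processes without a definite causal order can save an exponential amount of communication over one-way protocols, but the known saving disappears once the parties may talk back and forth. Here we show that an exponential saving is possible over causally ordered quantum protocols with any number of rounds and unlimited shared entanglement. For a total function on which such protocols need $\Omega(n^{1/3})$ qubits, we prove that there is a process matrix which needs only $(\log n)^{O(1)}$. An exponential gap also holds against every circuit with quantum control of the order of parties. The result follows from a general characterization: up to a polynomial, the communication needed with process matrices is the logarithm of the positive semidefinite rank of the output distribution. In particular, the bounded-error analogue of the log-rank conjecture is true for process matrices.
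\end{abstract}
\maketitle

\section{Introduction}

Communication complexity is one of the few settings in which exponential differences between physical resources can be proved without assumptions~\cite{buhrman}. One such resource is \emph{indefinite causal order}, described by process matrices~\cite{ocb} and exemplified by the quantum switch~\cite{switch}; see Ref.~\cite{review} for a review.

Feix, Ara\'ujo and Brukner~\cite{feix} gave a three-party game, with two qubits of communication, in which the switch raises the probability of success from $5/6$ to $1$. They asked whether the scaling of the communication could be improved as well. Gu\'erin \emph{et al.}~\cite{guerin} then found an exponential saving, for a task that was later run experimentally~\cite{wei}. That saving is relative to \emph{one-way} communication. As they point out, their $n$-qubit protocol can be replaced by $2n+2$ classical bits sent in both directions. Processes more general than the switch give advantages in query complexity~\cite{abbott} and, under hardness assumptions, in computation~\cite{shmueli}. To our knowledge, no asymptotic advantage in communication complexity over \emph{interactive} protocols has been shown for any process.

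Here we prove an exponential advantage over interactive quantum protocols with unlimited entanglement, for a task without a promise on the inputs. We first determine the communication complexity of every task with two input holders in the process matrix formalism, up to a polynomial. We then apply this to the \emph{sink function} of Chattopadhyay, Mande and Sherif~\cite{cms}, whose hardness for ordered quantum protocols is known~\cite{abt,sdw}. Our process has polylogarithmically many laboratories, each used once. It is not built from quantum switches, and we explain why no process of that kind could give such an advantage.

\section{Process matrix formalism}

We recall the notions that we need from Refs.~\cite{ocb,witness}. A \emph{laboratory} receives a system of dimension $d_I$ once, acts on it, and sends out a system of dimension $d_O$ once. We assume $d_Id_O\ge2$. A channel $\mathcal M$ applied in the laboratory is represented by its Choi--Jamio\l kowski (CJ) matrix $M=\sum_{ij}\ket i\!\bra j\otimes\mathcal M(\ket i\!\bra j)\ge0$. A \emph{process matrix} for $N$ laboratories is an operator $W$ such that
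\begin{equation}
W\ge0,\qquad \tr[W\,(M_1\otimes\dots\otimes M_N)]=1\quad\text{for all channels }M_1,\dots,M_N .
\label{eq:process}
\end{equation}
No order of the laboratories is assumed.

In a communication task, Alice and Bob receive inputs $x$ and $y$ from finite sets, and Charlie announces an outcome $c$ from a finite set $\mathcal C$, with $|\mathcal C|\ge2$. A \emph{process protocol} uses a process matrix that does not depend on $x$ and $y$. Charlie has one laboratory, in which he performs a measurement $\{M^C_c\}$. Every other laboratory belongs to Alice or to Bob and applies a channel that depends only on its owner's input. Laboratories interact only through $W$, even if they have the same owner. Writing $M^A_x$ and $M^B_y$ for the tensor products of Alice's and of Bob's channels, we have
\begin{equation}
p(c|x,y)=\tr[W\,(M^A_x\otimes M^B_y\otimes M^C_c)] .
\label{eq:born}
\end{equation}
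The \emph{cost} of the protocol is the number of qubits that enter or leave a laboratory,
\begin{equation}
m=\sum_{i=1}^N\log(d_{I_i}d_{O_i}),
\end{equation}
with logarithms in base two. This is stricter than the count of Refs.~\cite{feix,guerin}, where only outgoing qubits are charged. In particular, any entanglement supplied by the process is paid for.

\section{Communication with and without a definite order}

Our causally ordered benchmark is the standard \emph{interactive protocol}. The parties share an arbitrary entangled state for free, keep quantum memories, and exchange qubits for as many rounds as they like.

Coherent control of the order does not take us far from this benchmark. Consider a process protocol of cost $m$ whose process is a \emph{quantum circuit with quantum control of causal order}~\cite{qcqc}. Such a circuit has $N\le m$ steps. In each step a quantum register determines which laboratory acts, and every laboratory acts exactly once in every branch. This class contains the quantum switch and all causally separable processes~\cite{qcqc,wab,weipang}. Bob can run the circuit himself, including Charlie's part. At each step he sends Alice the register that names the active laboratory, together with the system destined for it. Controlled on the name, Alice applies a unitary dilation of that laboratory's channel if the laboratory is hers. She keeps the ancillas and returns the two registers. Hence
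\begin{equation}
\text{quantum control of order at cost $m$}\quad\Longrightarrow\quad\text{an interactive protocol with $O(m^2)$ qubits.}
\label{eq:qcqc}
\end{equation}

General processes behave differently. The \emph{positive semidefinite (PSD) rank} of a nonnegative matrix $g(x,y)$ is the least $r$ for which $g(x,y)=\tr[A_xB_y]$ with complex $r\times r$ matrices $A_x,B_y\ge0$~\cite{fiorini,fawzi}. For a conditional distribution $p$, let $r(p)$ be the largest PSD rank of the matrices $p(c|\cdot,\cdot)$, $c\in\mathcal C$. Equation~\eqref{eq:born} is already such a factorization, with $A_x=M^A_x$ and $B_y=\tr_{BC}[W(\id\otimes M^B_y\otimes M^C_c)]$. Every process protocol that produces $p$ therefore obeys
\begin{equation}
m\ge\log r(p).
\label{eq:lower}
\end{equation}

Our main technical result is a converse, which we prove in the Appendix. \emph{Let $p(c|x,y)$ be a probability distribution over $\mathcal C$ for every pair $(x,y)$, and let $0<\varepsilon\le1/2$. Then there is a process protocol of cost}
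\begin{equation}
m=O\!\left(\log^{31}\frac{|\mathcal C|\,r(p)}{\varepsilon}\right)
\label{eq:upper}
\end{equation}
\emph{whose output is within total variation distance $\varepsilon$ of $p(\cdot|x,y)$ for every $(x,y)$.} The implied constant is absolute, so the bound does not depend on the length of the inputs. Minimizing over the distributions that solve a given task, Eqs.~\eqref{eq:lower} and~\eqref{eq:upper} determine its complexity up to a polynomial and a small change in the error. This includes relations and promise problems, provided that $p$ is normalized on all pairs.

The PSD rank is known to characterize the communication needed to compute a matrix \emph{in expectation}~\cite{fiorini,kaniewski}, where an exponentially rare event may carry an exponentially large weight. For a normalized $p$, this amounts to postselecting on an event whose probability is the same for all inputs, much as in the efficiency bound of Ref.~\cite{llr}. A process matrix can also be viewed as a postselection, but its probability must be the same for \emph{all local operations}~\cite{agb}, including those that correspond to no input. Equation~\eqref{eq:upper} says that the first kind of postselection can be converted into the second at polynomial cost.

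\section{The tripartite sink game}

Alice and Bob each receive one bit for every edge of the complete graph on $n$ vertices. For $u<v$, the edge between $u$ and $v$ points from $u$ to $v$ if $x_{uv}\oplus y_{uv}=1$, and from $v$ to $u$ otherwise. Charlie has to compute~\cite{cms}
\begin{equation}
f(x,y)=\begin{cases}1&\text{if some vertex has no outgoing edge (a \emph{sink}),}\\0&\text{otherwise.}\end{cases}
\end{equation}
All input pairs are allowed. We write $p_{\text{succ.}}$ for the probability of a correct answer on the worst pair.

\subsection{Causally separable classical strategies}

Revealing the direction of one edge rules out one of its endpoints. After $n-1$ edges a single candidate is left, and its edges can be checked, so $O(n)$ bits suffice. Chattopadhyay, Mande and Sherif~\cite{cms} proved that every interactive randomized protocol with $p_{\text{succ.}}\ge2/3$ needs $\Omega(n)$ bits.

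\subsection{Causally separable quantum strategies}

Merging Charlie with Bob can only reduce the communication, so two-party lower bounds apply. Anshu, Boddu and Touchette~\cite{abt} proved that every two-party quantum protocol for $f$ with $p_{\text{succ.}}\ge2/3$, any number of rounds and any prior entanglement, exchanges
\begin{equation}
m^{\mathcal Q}=\Omega(n^{1/3})
\label{eq:causal}
\end{equation}
qubits. Sinha and de Wolf~\cite{sdw} obtained the bound independently. By Eq.~\eqref{eq:qcqc}, every causally separable process, and every circuit with quantum control of causal order, then has cost $\Omega(n^{1/6})$.

\subsection{Indefinite order of parties}

We now show that there is a process protocol with
\begin{equation}
p_{\text{succ.}}\ge1-\frac1n,\qquad m=O(\log^{63}n).
\label{eq:result}
\end{equation}
By Eq.~\eqref{eq:upper}, it is enough to find a distribution of small PSD rank that wins the game. As in Ref.~\cite{cms}, we add up $n$ equality tests, one for each vertex. The additional point to be proved is that the probability of the \emph{other} outcome has small PSD rank too.

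All products of matrices in this subsection are entrywise. We use three elementary facts. First, the PSD rank is subadditive and submultiplicative, by taking direct sums and tensor products. Second, a nonnegative matrix with $R$ distinct rows has PSD rank at most $R$, by taking diagonal factors. Third, the square of a real matrix of rank $R$ has PSD rank at most $R$, because $(a^{\mathrm T}b)^2=\tr[aa^{\mathrm T}bb^{\mathrm T}]$.

Let $e_{vu}(x,y)$ be $1$ if there is an edge from $v$ to $u$, and $0$ otherwise. Then $e_{vu}+e_{uv}=1$ for $u\ne v$. Label the vertices by strings in $\{0,1\}^\mu$, where $\mu=\lceil\log n\rceil$, and put $e_{vu}=0$ for unused labels $u$. Take a field $\F$ of characteristic two with $2\mu<|\F|\le4\mu$. The multilinear extension of $u\mapsto e_{vu}$ to $\F^\mu$ is a sum $X_v+Y_v$ of a multilinear polynomial known to Alice and one known to Bob. Let $\omega_v(x,y)$ be the fraction of points of $\F^\mu$ at which it vanishes. If $v$ is a sink, then $\omega_v=1$.

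For a direction $h\in\F^\mu$, let $\omega_{v,u,h}$ be the fraction of the values $\tau\ne0$ for which $X_v+Y_v$ vanishes at $u+\tau h$. Its average over $h$ is $\omega_v$. If $e_{vu}=1$, the polynomial is nonzero on this line and has degree at most $\mu$, so $\omega_{v,u,h}\le1/2$. Thus $\omega_v\le1/2$ whenever $v$ is not a sink. Moreover,
\begin{equation}
e_{vu}\left(\tfrac12-\omega_v\right)=\mathbb E_h\;e_{vu}\left(\tfrac12-\omega_{v,u,h}\right)
\end{equation}
is an average of $|\F|^\mu$ nonnegative matrices. Each depends on $x$ only through the restriction of $X_v$ to a line, so it has at most $|\F|^{\mu+1}$ distinct rows. The left-hand side therefore has PSD rank at most
\begin{equation}
R=|\F|^{2\mu+1}=2^{O(\log n\log\log n)} .
\end{equation}
The same bound holds for $e_{vu}$, which has two distinct rows, and for $\omega_v$ and $1-\omega_v$, by averaging over points. The latter average also shows that the ordinary rank of $\omega_v$ is at most $R$.

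Put $k=\lceil\log(2n^3)\rceil$, $s_v=\omega_v^k$, $S=\sum_vs_v$ and $\eta=n(n-1)2^{-k}\le1/(2n)$. We choose
\begin{equation}
p(1|x,y)=\frac{S}{1+\eta},\qquad p(0|x,y)=\frac{1+\eta-S}{1+\eta}.
\label{eq:psink}
\end{equation}
The first matrix has PSD rank at most $nR^k$. For the second we use the identities
\begin{align}
1+\eta-S&=(1-S)^2+\sum_vs_v(1-s_v)+\sum_{u\ne v}(2^{-k}-s_us_v),\\
2^{-k}-s_us_v&=e_{vu}(2^{-k}-s_v)+e_{vu}s_v(1-s_u)+e_{uv}(2^{-k}-s_u)+e_{uv}s_u(1-s_v),\\
e_{vu}(2^{-k}-s_v)&=e_{vu}\left(\tfrac12-\omega_v\right)\sum_{i=0}^{k-1}2^{-i}\omega_v^{k-1-i},
\qquad 1-s_v=(1-\omega_v)\sum_{i=0}^{k-1}\omega_v^i ,
\end{align}
where the sum over $u\ne v$ runs over ordered pairs. They express $1+\eta-S$ as the square of a matrix of rank at most $1+nR^k$, plus $O(n^2k)$ products of $O(k)$ nonnegative matrices of PSD rank at most $R$. Hence Eq.~\eqref{eq:psink} defines a probability distribution, and
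\begin{equation}
\log r(p)=O(k\log R)=O(\log^2n\,\log\log n).
\end{equation}
If there is a sink, then $S\ge1$. If there is none, then $S\le n2^{-k}\le\eta$. In both cases $p$ errs with probability at most $\eta$. Equation~\eqref{eq:upper} with $\varepsilon=1/(2n)$ now gives Eq.~\eqref{eq:result}, exponentially below the bound~\eqref{eq:causal}.

The separation does not rely on a party having several laboratories. Make each of Alice's and Bob's laboratories a separate party with its own input $x_i$ or $y_i$. Ask Charlie for $f(x_1,y_1)$ if all $x_i$ agree and all $y_i$ agree, and for $0$ otherwise. This is again a total function. Extend the process so that it gives all parties a common random seed and forwards an $O(\log n)$-bit fingerprint of each input to Charlie. The extension adds only a shared state and wires to Charlie, so Eq.~\eqref{eq:process} still holds. The cost stays polylogarithmic and the error is $O(1/n)$. Every party now acts exactly once, while Eq.~\eqref{eq:causal} still applies, by restricting to agreeing inputs.

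\section{Conclusions}

We have shown that indefinite causal order can reduce communication exponentially even when the ordered competitor has unlimited interaction and entanglement. Unlike the advantages of Refs.~\cite{feix,guerin}, this one cannot be reproduced by two-way signaling. Winning the sink game at polylogarithmic cost would also certify, from bounds on the dimensions alone, a process beyond quantum control of causal order.

The characterization by the PSD rank applies to every task. For example, let $f$ be a total Boolean function whose matrix has rank $R$. Since $f=f^2$ and $1-f=(1-f)^2$, the distribution that always gives the right answer has $r(p)\le R+1$. Thus \emph{$f$ has a process protocol with error $\varepsilon$ and cost polynomial in $\log[(R+1)/\varepsilon]$}. The corresponding statement for ordered deterministic protocols is the log-rank conjecture~\cite{lovasz}, for which the published upper bounds are powers of $R$ (see, e.g., Ref.~\cite{sudakov}).

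These are statements about the process matrix formalism. Our processes are obtained in part by a duality argument. We know of no physical implementation and do not claim that they are purifiable~\cite{purification}. The exponents are large and have not been optimized, so the advantage is asymptotic. It would be interesting to know whether it survives for purifiable processes, or when each party's laboratories must follow a local time order and may share a memory.

\appendix
\section{Proof of the upper bound for process protocols}

Here we prove Eq.~\eqref{eq:upper}. Apart from $p$, $\mathcal C$, $\varepsilon$ and $r=r(p)$, the notation is local to this Appendix.

We build a postselected experiment that reproduces $p$ when the parties use the intended operations. We then show that no no-signaling channel makes the postselection succeed noticeably more often. By duality, the experiment can then be completed to a process matrix.

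Several ingredients come from earlier work. The duality is that of Chiribella and Ebler~\cite{ebler}. Forcing no-signaling devices to give locally consistent answers by low-degree tests is the method of Kalai, Raz and Rothblum~\cite{krr}. Our version uses the self-correction argument of Rubinfeld and Sudan~\cite{rs} and the test for vanishing on a cube of Ben-Sasson and Sudan~\cite{bss}. Queries are hidden on random curves~\cite{bf} and answered by phases~\cite{kdw}. Their analysis uses an expansion like the fault-path expansion of Ref.~\cite{agp}. We prove the versions that we need.

\subsection{Reduction to no-signaling channels}

A joint channel on Alice's and Bob's laboratories is \emph{no-signaling} if the reduced output of every set of laboratories depends only on the reduced input of that set.

\begin{lemma}\label{lem:dual}
Let $E_c\ge0$ satisfy $\sum_c\tr[E_cM]\le1$ for the CJ matrix $M$ of every no-signaling channel. Then there is a process matrix in which Charlie receives a system of dimension $|\mathcal C|$ and, for every product channel $M$, obtains $c$ with probability at least $\tr[E_cM]$.
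\end{lemma}

\begin{proof}
Let $\mathcal L$ be the real span of the product channels, and $d_{\rm in}$ the total input dimension. If $M\in\mathcal L$ is positive and nonzero, then $d_{\rm in}M/\tr M$ is a positive affine combination of product channels, and hence a no-signaling channel. So the functional $M\mapsto\tr M/d_{\rm in}-\sum_c\tr[E_cM]$ is nonnegative on the positive elements of $\mathcal L$. The space $\mathcal L$ contains $\id$, a multiple of the completely depolarizing channel and an interior point of the positive cone. By Krein's extension theorem, the functional equals $\tr[E'M]$ on $\mathcal L$ for some $E'\ge0$. Add $E'$ to one of the $E_c$ and call the resulting operators $W_c$. Then $W=\sum_cW_c\otimes\ket c\!\bra c$ satisfies Eq.~\eqref{eq:process}, and Charlie reads $c$.
\end{proof}

\subsection{Normalization as a sum of local constraints}

Write $p(c|x,y)=\tr[A^c_xB^c_y]=\|(A_x^c)^{1/2}(B_y^c)^{1/2}\|_2^2$. Collect the real coordinates of the square roots in vectors $a(x),b(y)\in\mathbb R^d$, where $d=|\mathcal C|r^2$. Then $p(c|x,y)=g_c(a(x),b(y))$, where
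\begin{equation}
g_c(a,b)=(a\otimes b)^{\mathrm T}G_c\,(a\otimes b),\qquad G_c\ge0\ \text{real}.
\end{equation}
Put $g=\sum_cg_c$ and $G=\sum_cG_c$. Among the $a(x)$, choose a basis of their span with maximal volume, and use it as the coordinate basis. Do the same for the $b(y)$, and pad with zeros to dimension $d$. By Cramer's rule all coordinates now lie in $[-1,1]$. The nonzero diagonal entries of $G$ are values of $\sum_cp(c|x,y)=1$. By positivity, all entries of $G$ and of the $G_c$ lie in $[-1,1]$.

Let $\Delta=d^2+1$, and let $\mu(a)\in\mathbb R^\Delta$ list the monomials $1$ and $a_ia_{i'}$. Then $g(a,b)-1=\mu(a)^{\mathrm T}Y\mu(b)$ for a matrix $Y$ with entries in $[-1,1]$. This expression vanishes on all inputs. Let $O$ be the orthogonal projector onto the span of the vectors $\mu(a(x))$, and split $Y$ into $Y'=(\id-O)Y$ and $Y''=OY$. Their entries are at most $\Delta$ in modulus, and
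\begin{equation}
\mu(a(x))^{\mathrm T}Y'=0\quad\text{for all }x,\qquad Y''\mu(b(y))=0\quad\text{for all }y .
\label{eq:split}
\end{equation}
Introduce variables $\pi_{l,i}$ for $1\le l\le\Delta$ and $0<i<\Delta$, and put $\pi_{l,0}=\pi_{l,\Delta}=0$. Telescoping gives the polynomial identity
\begin{equation}
\mu(a)^{\mathrm T}Y'\mu(b)=\sum_{i,l}\left[Y'_{il}\,\mu_i(a)+\pi_{l,i-1}-\pi_{l,i}\right]\mu_l(b).
\end{equation}
Let Alice's \emph{list} consist of $a(x)$ and the partial sums $\pi_{l,i}(x)=\sum_{i'\le i}Y'_{i'l}\,\mu_{i'}(a(x))$. By Eq.~\eqref{eq:split}, every bracket vanishes on her list. Treat $Y''$ in the same way on Bob's side. We have then written $g-1$ identically as a sum of $2\Delta^2$ polynomials $h$ of degree at most four. Each involves at most four numbers from each list and vanishes on all inputs. Each list has at most $\Delta^2$ numbers, all in $[-\Delta^2,\Delta^2]$.

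Next, approximate each number to within $\Delta^22^{-t}$ by an expression $\Delta^2\sum_{i=1}^t2^{-i}s_i$ with signs $s_i=\pm1$. After padding, the lists become sign strings $s^A(x)$ and $s^B(y)$ with positions in $\{0,1\}^\ell$, where $\ell=\lceil\log(\Delta^2t)\rceil$. We call these strings \emph{valid}. Substitute the expressions into $g_c$, $g$ and $h$, and mark the results with a hat. Then
\begin{equation}
\hat g_c=(s^A\otimes s^B)^{\mathrm T}\hat G_c\,(s^A\otimes s^B),\quad \hat G_c\ge0,
\qquad\text{and}\qquad \hat g=1+\sum_h\hat h
\label{eq:local}
\end{equation}
for \emph{all} sign strings, valid or not. Each $\hat h$ depends on at most $w=4t$ signs of each party.

Before the substitution, all polynomials have degree at most four, and their coefficients, numbers of terms and arguments are bounded by $d^{O(1)}$. So there is a number $1\le H\le d^{O(1)}$, independent of $t$, such that the moduli of the entries of $\hat G=\sum_c\hat G_c$ sum to at most $H$, and
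\begin{equation}
\sum_h\max_{\rm all}|\hat h|\le H,\qquad
\sum_h\max_{\rm valid}|\hat h|\le H2^{-t},\qquad
\sum_c\big|\hat g_c(s^A(x),s^B(y))-p(c|x,y)\big|\le H2^{-t}.
\label{eq:H}
\end{equation}

We now fix the parameters. Let $t=\lceil\log(8H/\varepsilon)\rceil$, $\nu=w\ell$ and $D=2\nu$. Let $q$ be the least power of two with $q\ge D^2+2$, and let $J=2(q-1)$. Let $k$ be the least positive integer for which
\begin{equation}
\delta:=2kq^22^{-k}\qquad\text{satisfies}\qquad 2q(3J)^t\delta\le2^{-t}.
\label{eq:delta}
\end{equation}
Finally, let $K=(2q+1)k$ and $T=16K^2qk$. Since $k\ge t$ and $q\ge16$, we have $T\ge144\,tJ^2$.

\subsection{The operations of the parties}

We describe Alice's side; Bob's is the same. Let $\F$ be the field with $q$ elements, and $\chi:\F\to\{\pm1\}$ an additive character with $\chi(1)=-1$. We will repeatedly use that
\begin{equation}
\varphi(0)=\sum_{\tau\in\F\setminus\{0\}}\varphi(\tau)\qquad\text{for every polynomial $\varphi$ of degree at most }q-2 .
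\label{eq:sum}
\end{equation}

Let $P=P_x$ be the multilinear polynomial on $\F^\ell$ with $P(\alpha)\in\{0,1\}$ and $\chi(P(\alpha))=s^A_\alpha(x)$ for all $\alpha\in\{0,1\}^\ell$. Let $\Phi$ be the multilinear polynomial in $\nu+w$ variables with the following values on Boolean arguments: $\Phi(\alpha_1,\dots,\alpha_w,v_1,\dots,v_w)$ is $0$ if some input $x'$ has $P_{x'}(\alpha_i)=v_i$ for all $i$, and $1$ otherwise. Note that $\Phi$ does not depend on $x$. For $z\in\F^\ell$ and $\rho\in(\F^\ell)^t$, define the curve $\gamma_{z,\rho}(\tau)=z+\sum_{i=1}^t\tau^i\rho_i$.

There are polynomials $R_i$ and $Q_i$ of degree at most $D$, depending on $x$, for which the following three identities hold:
\begin{align}
P(z)&=\sum_{\tau\ne0}P(\gamma_{z,\rho}(\tau)),&&z\in\F^\ell,\ \rho\in(\F^\ell)^t,\label{eq:I1}\\
P(z)^2+P(z)&=\sum_{i=1}^{\ell}(z_i^2+z_i)R_i(z),&&z\in\F^\ell,\label{eq:I2}\\
\Phi\big(z,P(z^{(1)}),\dots,P(z^{(w)})\big)&=\sum_{i=1}^{\nu}(z_i^2+z_i)Q_i(z),&&z=(z^{(1)},\dots,z^{(w)})\in\F^\nu .\label{eq:I3}
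\end{align}
The first is Eq.~\eqref{eq:sum}, since $t\ell\le q-2$. In the other two, the left-hand side has degree at most $D$ and vanishes on the Boolean cube. Division by the $z_i^2+z_i$ leaves a multilinear remainder that vanishes on the cube and is therefore zero.

Identify $\F^\ell$ with the first $\ell$ coordinates of $\F^\nu$, and collect $P$, the $R_i$ and the $Q_i$ in one map $\Pi_x:\F^\nu\to\F^{1+\ell+\nu}$. Each identity then has the form
\begin{equation}
\Theta\big(\zeta,\Pi_x(\lambda_1\zeta),\dots,\Pi_x(\lambda_L\zeta)\big)=0\qquad\text{for all }\zeta .
\label{eq:Theta}
\end{equation}
Here $\zeta$ ranges over a vector space over $\F$, the $\lambda_i$ are linear maps, $L\le q$, and $\Theta$ is a polynomial of degree at most $D$ that does not depend on $x$.

Alice has two pools of $10Tq^2K$ laboratories each. In the intended operation, a \emph{value laboratory} measures its input $\ket z$, $z\in\F^\nu$, and outputs $\ket{\Pi_x(z)}$. A \emph{phase laboratory} applies the unitary $\ket z\mapsto\chi(P_x(z))\ket z$, $z\in\F^\ell$.

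\subsection{The postselected experiment}

We now describe an ordinary experiment that can be run on any joint channel. All inputs are prepared in advance, every question goes to its own laboratory, and unused laboratories receive a fixed basis state. Outputs of value laboratories are read in the computational basis.

A \emph{reading} at $z\in\F^\nu$ picks a uniformly random $u\in\F^\nu$, asks value laboratories for the points $z+\tau u$ with $\tau\ne0$, and adds the answers. A \emph{decoder} at $z$ makes $K$ independent readings and returns the most frequent result, with ties broken by a fixed rule. We write $v(z)$ for the component of this result that stands for $P(z)$. There are five types of test for each party:
\begin{itemize}
\item The \emph{line test} picks independent uniform $z,u\in\F^\nu$ and asks for $z+\tau u$, $\tau\in\F$. It checks that each component of the answers is a polynomial of degree at most $D$ in $\tau$.
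\item Each of the three \emph{identity tests} picks a uniform $\zeta$, runs decoders at $\lambda_1\zeta,\dots,\lambda_L\zeta$, and checks Eq.~\eqref{eq:Theta} on their results.
\item The \emph{coherence test} picks independent uniform $z,z'\in\F^\ell$, runs decoders at both points, and sets $\theta=\chi(v(z)+v(z'))$. It sends the second register of $(\ket{0,z}+\ket{1,z'})/\sqrt2$ through a phase laboratory and keeps the first as a reference. It passes if a projective measurement finds the pair in the state $(\ket{0,z}+\theta\ket{1,z'})/\sqrt2$.
\end{itemize}
The experiment runs $T$ independent tests of each of the ten types. We write $\Acc$ both for the event that all of them pass and for its projector.

In addition, it makes one \emph{coherent query} to each party, using the isometry
\begin{equation}
V\ket\alpha=\ket\alpha\otimes q^{-t\ell/2}\sum_{\rho}\ket\rho\bigotimes_{\tau\ne0}\ket{\gamma_{\alpha,\rho}(\tau)},\qquad\alpha\in\{0,1\}^\ell .
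\end{equation}
It prepares the unnormalized vector $\sum_{\alpha,\beta}V\ket\alpha\otimes V\ket\beta$. The curve points of the first factor go through phase laboratories of Alice, and those of the second through phase laboratories of Bob. These are the $J$ \emph{main} laboratories. The other registers are kept. Afterwards the experiment postselects on $\Acc$ and applies $V^\dagger\otimes V^\dagger$. Let $\Gamma\ge0$ be the resulting unnormalized state of the registers $\alpha,\beta$.

The operator $\Gamma$ depends linearly and completely positively on the CJ matrix $M$ of the joint channel. Hence $\tr[\hat G_c\Gamma]=\tr[E_cM]$ for some $E_c\ge0$. Let $\bar E_c$ be the average of $E_c$ over all permutations of the laboratories within each of the four pools.

For the intended operations, every reading is correct by Eq.~\eqref{eq:sum}, and every test passes. By Eq.~\eqref{eq:I1}, the vector $V\ket\alpha$ just acquires the sign $s^A_\alpha(x)$, and likewise for Bob. The intended channel is also invariant under the permutations. Therefore
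\begin{equation}
\tr[\bar E_c\,(M^A_x\otimes M^B_y)]=\hat g_c(s^A(x),s^B(y)).
\label{eq:complete}
\end{equation}
In the next two subsections we prove that every no-signaling channel satisfies
\begin{equation}
\sum_c\tr[\bar E_cM]\le1+7H2^{-t}.
\label{eq:sound}
\end{equation}
Moving the average from $E_c$ to $M$, it suffices to bound $\tr[\hat G\Gamma]$ for a no-signaling channel that is invariant under the permutations. We fix such a channel.

\subsection{Consistency of the decoded values}

We may add further experiments on unused laboratories, or drop experiments whose results we ignore. By no-signaling, this does not change the statistics of the rest. The pools are large enough for every such addition below. We write $\Prs[\mathcal E]$ for the probability that both $\mathcal E$ and $\Acc$ occur.

\begin{lemma}\label{lem:sample}
For $j$ additional independent tests on disjoint laboratories, $\Prs[\text{all fail}]\le(j/T)^j$. For $k$ additional independent trials on disjoint laboratories, each containing at most $B$ possibly overlapping tests, $\Prs[\text{every trial contains a failed test}]\le(Bk/T)^k$.
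\end{lemma}

\begin{proof}
Suppose that $j_i$ of the additional tests have type $i$. The $T+j_i$ tests of this type are exchangeable. The event that exactly the additional tests fail is thus one of $\prod_i\binom{T+j_i}{j_i}\ge(T/j)^j$ disjoint events of equal probability. The second claim follows by a union bound over the choice of one test in each trial.
\end{proof}

\begin{lemma}\label{lem:decode}
Each of the following statements, about independent readings or decoders on one party's unused laboratories, fails with $\Prs$ at most the bound given.
\begin{enumerate}
\item[(a)] Among $2K$ readings at a fixed point, all but fewer than $2k$ give the same result. Bound: $2^{-k}$.
\item[(b)] For fixed $z,z'$, the results of decoders at $z+\sigma z'$, $\sigma\in\F$, form a polynomial of degree at most $D$ in $\sigma$. Bound: $(q+1)2^{-k}$.
\item[(c)] For a fixed identity and a fixed $\zeta$, decoders at $\lambda_1\zeta,\dots,\lambda_L\zeta$ satisfy Eq.~\eqref{eq:Theta}. Bound: $\delta$.
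\item[(d)] The signs $\chi(v(\alpha))$ decoded at any $w$ or fewer fixed positions agree with some valid string. Bound: $q\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Consider two readings at $z$, with directions $u$ and $u'$. Add the questions $z+\sigma u+\tau u'$ for all $\sigma,\tau\ne0$. For each fixed $\sigma\ne0$, these questions and the question $z+\sigma u$ of the first reading form a line test. The same holds for each fixed $\tau\ne0$ and the second reading. If these $2(q-1)$ tests pass, then by Eq.~\eqref{eq:sum} both readings equal the sum of the new answers. By Lemma~\ref{lem:sample} and a union bound, $k$ disjoint disagreeing pairs exist with $\Prs\le(2K)^{2k}(2qk/T)^k=2^{-k}$. Otherwise, remove a maximal family of disjoint disagreeing pairs. This removes fewer than $2k$ readings, and the rest agree.

(b) Add $K$ independent grids. A grid picks uniform $u,u'$ and asks for $z+\sigma z'+\tau(u+\sigma u')$, for all $\sigma\in\F$ and $\tau\ne0$. For fixed $\sigma$, this is a reading at $z+\sigma z'$. For fixed $\tau$, it is a line test with base point $z+\tau u$ and direction $z'+\tau u'$. If all its line tests pass, the readings of the grid form a polynomial of degree at most $D$ in $\sigma$, being a sum of such polynomials.

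By Lemma~\ref{lem:sample}, $k$ or more grids contain a failed test with $\Prs\le K^k(qk/T)^k\le2^{-k}$. For each $\sigma$, apply (a) to the $K$ readings of the decoder together with the $K$ readings of the grids. Suppose that none of these $q+1$ exceptional events occurs. Since $K>4k$, each decoder returns the common result, and fewer than $2k$ grids disagree with it. Fewer than $k+2kq=K$ grids then fail a test or disagree with some decoder. Any remaining grid proves the claim.

(c) Pick $k$ independent uniform directions $\xi_1,\dots,\xi_k$ in the space of $\zeta$. For every $i$ and every $\tau\ne0$, add an identity test at the uniformly distributed point $\zeta+\tau\xi_i$. Condition on the $\xi_i$ and apply (b) to the $kL$ lines $\tau\mapsto\lambda_l(\zeta+\tau\xi_i)$, using the given decoders at $\tau=0$. Outside the exceptional events, the value of $\Theta$ along each line $\zeta+\tau\xi_i$ is a polynomial in $\tau$ of degree at most $D^2\le q-2$. If it is nonzero at $\tau=0$, it is also nonzero at some $\tau\ne0$, so each of the $k$ lines contains a failed test. By Lemma~\ref{lem:sample} this has $\Prs\le(qk/T)^k\le2^{-k}$. The total is at most $[kL(q+1)+1]2^{-k}\le\delta$.

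(d) Add decoders if necessary, so that there are $w$ positions $\alpha_1,\dots,\alpha_w$, with repetitions allowed. Add one more decoder at the point $(\alpha_1,\dots,\alpha_w)\in\F^\nu$. Apply (c) to Eq.~\eqref{eq:I2} at each $\alpha_i$, and to Eq.~\eqref{eq:I3} at this last point. The right-hand sides vanish at Boolean points. So all $v(\alpha_i)$ lie in $\{0,1\}$ and $\Phi$ vanishes on them, which is the claim. The exceptions have $\Prs\le(w+1)\delta\le q\delta$.
\end{proof}

\subsection{The coherent query}

We show that the entries of $\Gamma$ are close to the values of a single linear functional on products of decoded signs.

Fix $\alpha,\beta,\alpha',\beta'$, and choose four independent random curves starting at these points. For a main laboratory $j\in\{1,\dots,J\}$, let $z_j$ be its point on the curve from $\alpha$ or $\beta$, and $z_j'$ its point on the curve from $\alpha'$ or $\beta'$. Since Vandermonde matrices are invertible, any $t$ of the pairs $(z_j,z'_j)$ are independent and uniform, whatever the starting points.

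The registers $\alpha$, $\beta$ and $\rho$ never enter a laboratory. The entry $\Gamma_{\alpha\beta,\alpha'\beta'}$ is therefore the average over the curves of $\bra{\mathbf z}\mathcal N_\Acc(\ket{\mathbf z}\!\bra{\mathbf z'})\ket{\mathbf z'}$. Here $\mathbf z=(z_j)_j$, $\mathbf z'=(z'_j)_j$, and $\mathcal N_\Acc$ is the trace-nonincreasing map induced on the main laboratories by postselecting on $\Acc$. In particular, the diagonal entries of $\Gamma$ lie in $[0,1]$.

We express this average through another experiment. Give each main laboratory a reference qubit and the input $(\ket{0,z_j}+\ket{1,z'_j})/\sqrt2$. On its reference and output, define $C_j=2\ket{1,z_j'}\!\bra{0,z_j}$. Let $\langle\cdot\rangle$ denote the expectation in the output state, averaged over all classical random choices. Then
\begin{equation}
\Gamma_{\alpha\beta,\alpha'\beta'}=\Big\langle\Acc\prod_{j=1}^JC_j\Big\rangle .
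\label{eq:entry}
\end{equation}
Although $\|C_j\|=2$, these factors do not enlarge our estimates.

\begin{lemma}\label{lem:CS}
Let $U$ be a set of main laboratories. Let $X$ and $X'$ be projectors and $B$ an operator with $\|B\|\le1$. They may depend on the random choices, but must not act on the outputs or references of $U$. Then $|\langle XBX'\prod_{j\in U}C_j\rangle|\le\sqrt{\langle X\rangle\langle X'\rangle}$.
\end{lemma}

\begin{proof}
Fix the random choices and an isometric dilation of the channel. Let $\Psi$ and $\Psi'$ be the output vectors when the laboratories in $U$ receive $\ket{\mathbf z_U}$ and $\ket{\mathbf z'_U}$, respectively, with all other inputs unchanged. The expectation equals $\bra{\Psi'}\big(XBX'\otimes\ket{\mathbf z'_U}\!\bra{\mathbf z_U}\big)\ket\Psi$, whose modulus is at most $\|X\Psi'\|\,\|X'\Psi\|$. By no-signaling, the squares of these norms are the expectations of $X$ and $X'$. Now average and use the Cauchy--Schwarz inequality.
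\end{proof}

Add decoders at every $z_j$ and $z'_j$, and put $\theta_j=\chi(v(z_j)+v(z'_j))$. We regard decoded values as diagonal operators on the outputs of value laboratories. Laboratory $j$ and its two decoders now form a coherence test. Let $F_j$ be the projector onto its failure, and define
\begin{equation}
Z_j=\theta_jC_j-\id,\qquad Z_S=\prod_{j\in S}Z_j,\qquad F_S=\prod_{j\in S}F_j .
\end{equation}
Operators with different $j$ act on different systems, and $\|Z_j\|\le3$. The expectation of $\theta_jC_j$ in the passing state is $1$, so $(\id-F_j)Z_j(\id-F_j)=0$. Equivalently,
\begin{equation}
Z_j=F_jZ_j+(\id-F_j)Z_jF_j .
\end{equation}
Multiplying out gives $Z_S=\sum_{S'\subseteq S}F_{S'}B_{S'}F_{S\setminus S'}$ with $\|B_{S'}\|\le3^{|S|}$.

If $|S|\le t$, the tests in $S$ are independent, and Lemma~\ref{lem:sample} gives $\langle\Acc F_{S'}\rangle\le(t/T)^{|S'|}$ for all $S'\subseteq S$. Apply Lemma~\ref{lem:CS} to each term, with $X=\Acc F_{S'}$ and $X'=\Acc F_{S\setminus S'}$. For every $U$ disjoint from $S$, and every function $\phi$ of the results of additional decoders outside the tests in $S$, we obtain
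\begin{equation}
\Big|\Big\langle\Acc\,\phi\,Z_S\prod_{j\in U}C_j\Big\rangle\Big|\le\big(6\sqrt{t/T}\big)^{|S|}\max|\phi|\le(2J)^{-|S|}\max|\phi|\qquad(|S|\le t).
\label{eq:small}
\end{equation}

Next add a decoder at each distinct position among $\alpha,\alpha'$ on Alice's side and among $\beta,\beta'$ on Bob's. Let $\phi=s^A_\alpha s^A_{\alpha'}s^B_\beta s^B_{\beta'}$, evaluated on the decoded signs. If the decoded values satisfy Eq.~\eqref{eq:I1} on all four curves, then $\phi\prod_j\theta_j=1$. By Lemma~\ref{lem:decode}(c), this fails with $\Prs\le4\delta$. Apply Lemma~\ref{lem:CS} with $X=X'$ projecting onto this failure and $\Acc$. It shows that Eq.~\eqref{eq:entry} differs by at most $8\delta\le2^{-t}$ from $\langle\Acc\,\phi\prod_j(\id+Z_j)\rangle$.

Expand the product, and group the subsets of size at least $t$ by their $t$ smallest elements:
\begin{equation}
\prod_{j=1}^J(\id+Z_j)=\sum_{|S|<t}Z_S+\sum_{|S|=t}Z_S\prod_{j>\max S}\theta_jC_j .
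\end{equation}
By Eq.~\eqref{eq:small}, the second sum contributes at most $J^t(2J)^{-t}=2^{-t}$. Hence
\begin{equation}
\big|\Gamma_{\alpha\beta,\alpha'\beta'}-\Lambda(s^A_\alpha s^A_{\alpha'}s^B_\beta s^B_{\beta'})\big|\le2^{1-t},
\qquad\text{where}\qquad\Lambda(\phi):=\sum_{|S|<t}\langle\Acc\,\phi\,Z_S\rangle .
\label{eq:Lambda}
\end{equation}

In the term of $\Lambda$ labeled by $S$, we may drop the main laboratories outside $S$ and their decoders. The remaining pairs $(z_j,z_j')$ are independent and uniform. \emph{The functional $\Lambda$ is therefore the same for all entries of $\Gamma$.} It is defined for any function $\phi$ of at most $w$ signs of each party, by running one decoder per position. By no-signaling, decoders at further positions do not change its value. It thus agrees with its linear extension from multilinear monomials, and we may apply it to Eq.~\eqref{eq:local}:
\begin{equation}
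\Lambda(\hat g)=\Lambda(1)+\sum_h\Lambda(\hat h).
\end{equation}

Taking a diagonal entry in Eq.~\eqref{eq:Lambda} gives $|\Lambda(1)|\le1+2^{1-t}$. To bound $\Lambda(\hat h)$, split $\hat h$ according to whether the decoded signs of both parties agree with valid strings. On the part where they do, use Eq.~\eqref{eq:small} and $\sum_S(2J)^{-|S|}\le e^{1/2}<2$. The other event has $\Prs\le2q\delta$ by Lemma~\ref{lem:decode}(d). Its projector commutes with $Z_S$, and $\sum_{|S|<t}\|Z_S\|\le(3J)^t$. With Eq.~\eqref{eq:delta} we get
\begin{equation}
|\Lambda(\hat h)|\le2\max_{\rm valid}|\hat h|+2^{-t}\max_{\rm all}|\hat h| .
\end{equation}
By Eq.~\eqref{eq:H}, these terms sum to at most $3H2^{-t}$. The moduli of the entries of $\hat G$ sum to at most $H$, so Eq.~\eqref{eq:Lambda} gives
\begin{equation}
\tr[\hat G\Gamma]\le|\Lambda(\hat g)|+2^{1-t}H\le1+(2+3H+2H)2^{-t}\le1+7H2^{-t}.
\end{equation}
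This proves Eq.~\eqref{eq:sound}.

\subsection{Error and cost}

Apply Lemma~\ref{lem:dual} to the operators $\bar E_c/(1+7H2^{-t})$, and let the parties use the intended operations. By Eq.~\eqref{eq:complete}, Charlie's distribution $p'$ satisfies $p'(c|x,y)\ge\hat g_c(s^A(x),s^B(y))/(1+7H2^{-t})$. With Eq.~\eqref{eq:H}, the total variation distance is
\begin{equation}
\sum_c\max\{0,\;p(c|x,y)-p'(c|x,y)\}\le H2^{-t}+7H2^{-t}\le\varepsilon .
\end{equation}

Let $\kappa=\log(|\mathcal C|r/\varepsilon)$, and let $\tilde O$ hide powers of $\log\kappa$. Then $t,\ell,w=O(\kappa)$, $\nu=O(\kappa^2)$ and $q=O(\kappa^4)$. It follows that $k=\tilde O(\kappa)$, $K=\tilde O(\kappa^5)$ and $T=\tilde O(\kappa^{15})$. Alice and Bob have $40Tq^2K=\tilde O(\kappa^{28})$ laboratories in total. Each receives and sends $O(\nu\log q)=\tilde O(\kappa^2)$ qubits, and Charlie receives $\log|\mathcal C|\le\kappa$. The cost is $\tilde O(\kappa^{30})=O(\kappa^{31})$, which proves Eq.~\eqref{eq:upper}.

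\end{document}
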